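\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{ther}{Theorem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\Mt{\widetilde{M}}
\def\Mb{\overline{M}}
\def\ft{\tilde{f}}
\def\fb{\bar{f}}
\def\xh{\hat{x}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Non-invertible Anosov maps of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A self-covering of a closed manifold may be hyperbolic without being either
invertible or expanding. Such maps, the Anosov endomorphisms, were introduced
by Ma\~n\'e--Pugh~\cite{mane-pugh} and Przytycki~\cite{przytycki}. Their
unstable directions depend on a choice of backward orbit, so in general the
manifold carries no unstable foliation. On a nilmanifold their dynamics is
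described by a linear model~\cite{aoki-hiraide}, and the basic open question
is whether the underlying manifold must always be homeomorphic to an
infranilmanifold. For expanding maps this is Gromov's theorem~\cite{gromov}.
The classical methods for diffeomorphisms require a one-dimensional invariant
bundle~\cite{franks,newhouse,hiraide}, or quantitative control of the
foliations~\cite{brin-manning,hammerlindl}, or a geometric structure given in
advance~\cite{neofytidis}. Dimension four is the first in which both the stable
and the unstable directions can have dimension greater than one.

In this paper we answer the question for transitive non-invertible maps of
$4$-manifolds, by means of Seiberg-Witten theory. Throughout, $M$ is a closed
connected smooth manifold. A smooth covering map $f\colon M\to M$ is an
{\em Anosov endomorphism} if there is a continuous $Df$-invariant subbundle
$E^s\subset TM$ such that $Df$ uniformly contracts $E^s$ and uniformly expands
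$TM/E^s$. We write $s$ and $u$ for the ranks of these two bundles, and $d$ for
the number of sheets of $f$. The map is {\em transitive} if it has a dense
forward orbit.

\begin{ther}\label{main}
If a closed $4$-manifold $M$ admits a transitive Anosov endomorphism with
$d\geq 2$, then $M$ is homeomorphic to an infranilmanifold. If moreover
$s\geq 2$, then $M$ is homeomorphic to a flat manifold.
\end{ther}

The main case is $s=u=2$. In section 2 we construct closed forms which are
positive on the stable and on the unstable directions; these suffice for the
cases $s=1$ and $u=1$, which are treated in section 3. When $s=2$ they combine
to give a symplectic form with $c_1=0$. The Seiberg-Witten invariant of a spin
structure is then odd on every finite cover of $M$, and this bounds the Betti
numbers of all of these covers. In section 4 we turn the bound into a
divisibility property of the number of periodic points, and deduce that a
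finite cover has the rational cohomology ring of $T^4$. Section 5 identifies
its universal cover.

We will use the following standard facts
(see~\cite{przytycki,mane-pugh,aoki-hiraide}). Let $M_f$ be the compact
connected space of full orbits $\xh=(x_k)_{k\in\Z}$, and let $\hat f$ be the
shift. There is a continuous invariant family of complements
$E^u(\xh)\subset T_{x_0}M$ to $E^s$, and a number $\theta<1$, such that
$$
|Df^n v|\leq C\theta^n|v| \quad (v\in E^s),\qquad
|Df^n v|\geq C^{-1}\theta^{-n}|v| \quad (v\in E^u(\xh)).
$$
Here and below $C$ is a positive constant whose value may change. The bundle
$E^s$ is tangent to a foliation $W^s$ of $M$, and the unstable sets of $\hat f$
form a lamination $W^u$ of $M_f$, whose leaves are immersed in $M$ tangent to
$E^u$. If $f$ lifts to a diffeomorphism of a covering space, as it does for the
universal cover $\Mt$, then the lift has stable and unstable foliations by
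Euclidean spaces, with uniform {\em local product structure}. That is, there are
$r,\epsilon>0$ such that for $x$ and $y$ less than $\epsilon$ apart, the discs
of radius $r$ in $W^u(x)$ and $W^s(y)$ meet in a single point $[x,y]$.

Transitivity implies that the periodic points of $\hat f$ are dense in $M_f$,
and this is the only form in which we use it. Since $M_f$ is connected, the
spectral decomposition then shows that $\hat f$ is mixing, so that all of its
stable and unstable sets are dense.

Density of periodic points passes to powers of $f$. It also passes to a lift
$f'$ of $f$ to a finite regular cover $M'$ with group $Q$. Indeed, $M_f$ is the
quotient of $M'_{f'}$ by a free action of the finite group $\varprojlim Q$, the
limit being taken over the endomorphism induced by $f'$. Any finite cover is
covered by one to which $f$ lifts, because the intersection of all subgroups of
index at most $m$ in $\pi=\pi_1M$ is preserved by every endomorphism. We will
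show that some finite cover of $M$ is aspherical with virtually nilpotent
fundamental group, and so we are free to make such replacements. In particular
we assume that $E^s$ and $TM/E^s$ have orientations preserved by $f$, and that
$f$ has a fixed point. We orient $M$ as $E^u\oplus E^s$, choose a lift
$\ft\colon\Mt\to\Mt$ with a fixed point $o$, and write $\phi$ for the
corresponding injection $\pi\to\pi$, whose image has index $d$.

\section{Closed forms along $E^s$ and $E^u$}
Recall from~\cite{ruelle-sullivan,sullivan} that a transverse invariant measure
for an oriented compact lamination defines a closed current: one integrates a
form over the plaques, and then against the measure. By a theorem of
Plante~\cite{plante}, a nonzero such measure exists whenever some leaf has
subexponential volume growth. The leaves of $W^s$ and $W^u$ have polynomial
growth, since a ball of radius $R$ in a leaf is carried into a unit ball by
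$O(\log R)$ iterates, each of which distorts lengths by a bounded factor. The
forms we need are obtained by smoothing the resulting currents. The dimension
of $M$ is arbitrary in this section and the next. Note that $u\geq1$, because
$f$ is onto.

\begin{proposition}\label{forms}
Suppose that $s\geq1$. Then $W^s$ has a transverse invariant measure of full
support. There are smooth closed forms $\alpha$ of degree $u$ and $\beta$ of
degree $s$ on $M$ such that:
\begin{enumerate}
\item $\alpha$ is positive on every $E^u(\xh)$, and $\beta$ is positive on $E^s$;
\item $[\alpha]\cup[\beta]\neq0$;
\item $f^*[\alpha]=\mu[\alpha]$ and $f^*[\beta]=\lambda[\beta]$, where
$0<\lambda<1$ and $\lambda\mu=d$.
\end{enumerate}
\end{proposition}

\begin{proof}
For either lamination, the transverse invariant measures whose product with
leafwise volume has total mass one form a nonempty compact convex set. Pull-back
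by $f$ (for $W^s$) and push-forward by $\hat f$ (for $W^u$), followed by
normalization, are continuous self-maps of these sets. The Schauder--Tychonoff
theorem gives measures $\nu^s$ and $\nu^u$ with
$$f^*\nu^s=\mu\nu^s,\qquad \hat f_*\nu^u=\kappa\nu^u,\qquad \mu,\kappa>0 .$$
The support of $\nu^u$ contains a leaf, so it is all of $M_f$. The support $S$
of $\nu^s$ is a closed union of leaves with $f^{-1}S=S$. Hence it contains a set
$\bigcup_n f^{-n}W^s(f^nx)$, which is the projection of a stable set of
$\hat f$, and so $S=M$.

Let $T^s$ and $T^u$ be the associated closed currents on $M$, the second one
being pushed down from $M_f$. Each has the form $T(\eta)=\int\eta(\xi)\,dm$,
where $\xi$ is the positive unit multivector tangent to the leaves and $m$ is a
measure of full support. Choose vector fields $V_1,\dots,V_N$ which span $TM$,
and for $y\in\R^N$ let $\psi_y$ be the time-one map of $\sum y_iV_i$. Let
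$\rho\geq0$ be a smooth function on $\R^N$ with integral one and small support,
such that $\rho(0)>0$. The current
$$T_\rho=\int\rho(y)\,(\psi_y)_*T\,dy$$
is closed and homologous to $T$. Since $y\mapsto\psi_y(x)$ is a submersion for
small $y$, we have $T_\rho(\eta)=\int_M\eta(\Xi)\vol$ for a smooth multivector
field $\Xi$. The value of $\Xi$ at a point $z$ is an integral of the
multivectors $D\psi_y(\xi)$ based at $z$ against a positive measure, which is
nonzero because $m$ has full support. The form $\iota_\Xi\vol$ is closed and, up
to sign, Poincar\'e dual to $T$.

The spaces $E^s(x_0)$ and $E^u(\xh)$ are uniformly transverse, with constant
intersection sign. So if the support of $\rho$ is small enough, the form
obtained from $T^s$ has a fixed sign on all of the $E^u(\xh)$, and the form
obtained from $T^u$ has a fixed sign on $E^s$. Adjusting signs gives $\alpha$
and $\beta$ satisfying (1). Their product is $\pm T^u(\alpha)\neq0$, which is (2).

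By construction $f^*[\alpha]=\mu[\alpha]$ and $f_![\beta]=\kappa[\beta]$, where
$f_!$ is the transfer. Since $f_!f^*=d$ on the finite dimensional space
$H^*(M;\R)$, we get $f^*[\beta]=\lambda[\beta]$ with $\lambda=d/\kappa$. Now (2)
gives $\lambda\mu=d$. Finally, $\lambda^nT^s(\beta)=T^s((f^n)^*\beta)$ tends to
zero because $E^s$ is contracted, and $T^s(\beta)>0$. Thus $\lambda<1$.
\end{proof}

\section{Leaves of codimension one}
The cases in which one of the two directions is a line do not need gauge
theory. The first half of the next proof is the familiar argument for
diffeomorphisms (cf.~\cite{franks,hiraide}). In the second half the
codimension one foliation exists only on $\Mt$, and is not preserved by $\pi$.
There we estimate the growth of $\pi$, in the manner
of~\cite{brin-manning,hammerlindl}.

\begin{proposition}\label{codimone}
Suppose that $s\geq 1$. If $u=1$, then $\Mt$ is contractible and $\pi$ is
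abelian. If $s=1$, then $\Mt$ is contractible and $\pi$ is virtually nilpotent.
\end{proposition}

\begin{proof}
Suppose first that $u=1$. No element $\gamma\neq1$ of $\pi$ preserves a stable
leaf in $\Mt$, because $\ft^n(x)$ and $\ft^n(\gamma x)=\phi^n(\gamma)\ft^n(x)$
stay a definite distance apart. Thus $W^s$ has no compact leaves in $M$, and the
measure $\nu^s$ has no atoms. Integrating it along paths gives a continuous
function $G\colon\Mt\to\R$, constant on stable leaves, and a homomorphism
$c\colon\pi\to\R$ with $G\circ\gamma=G+c(\gamma)$.

Take a flow on $M$ which is positively transverse to $W^s$. As $\nu^s$ has full
support and $M$ is compact, $G$ maps each lifted flow line homeomorphically onto
$\R$. Hence $\Mt\cong G^{-1}(0)\times\R$. The set $G^{-1}(0)$ is therefore
connected, so it is a single stable leaf, and $\Mt$ is contractible. The kernel
of $c$ preserves this leaf, and so is trivial.

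Now suppose that $s=1$, and let $b\colon\Mt\to\R$ be a primitive of the lift of
$\beta$. It is Lipschitz, and $b\circ\ft-\lambda b$ is bounded. It follows that
$\lambda^n\,b\circ\ft^{-n}$ converges uniformly to a function $G$ such that
$G-b$ is bounded and $G\circ\ft=\lambda G$. This function is constant on
unstable leaves. If $x$ and $y$ lie on one stable leaf, at leafwise distance
$\ell$, then the positivity of $\beta$ gives
\begin{equation}\label{qi}
|G(x)-G(y)|\geq C^{-1}\ell-C .
\end{equation}
Applying this to the backward iterates of $x$ and $y$, we see that $G$ is
injective on each stable leaf, and so maps it homeomorphically onto $\R$. Hence
$\Mt\cong L\times\R$, where $L=G^{-1}(0)$. If $x,y\in L$ are less than
$\epsilon$ apart, then $[x,y]\in L\cap W^s(y)=\{y\}$, so they lie within
distance $r$ of each other on one unstable leaf. Since $L$ is connected, it is
the single leaf $W^u(o)$, and $\Mt$ is contractible.

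Let $P\colon\Mt\to L$ be the projection along stable leaves. Choose
$\delta<\epsilon/3$ so that distinct points of the orbit $\pi o$ are at least
$3\delta$ apart. For large $R$, inequality \eqref{qi} shows that the ball
$B(o,R)\subset\Mt$ lies within stable distance $CR$ of $L$. So there is an
$n=O(\log R)$ for which $\ft^nB(o,R)$ lies within stable distance $\delta$ of
$L$. A point of this image is joined to $o$, inside the image, by a path of
length at most $R^C$. Cut the path into pieces of length at most $\delta$. The
projections of the ends of a piece are within distance $r$ in $L$, by the
previous paragraph. Thus $P\ft^nB(o,R)$ lies in a ball of $L$ of radius $R^C$.

On the other hand, $\ft^n$ maps $\pi o$ injectively into itself, so $P\ft^n$
sends distinct points of $\pi o\cap B(o,R)$ to points at least $\delta$ apart.
Since $L$ has polynomial growth, there are at most $R^C$ such points. So $\pi$
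has polynomial growth, and it is virtually nilpotent by~\cite{gromov}.
\end{proof}

\section{The cohomology ring when $s=2$}
In this section $M$ has dimension four, $s=u=2$, and $d\geq2$. The Euler
characteristic and the signature are multiplicative under coverings, so both
vanish, and
\begin{equation}\label{betti}
b^+(M)=b^-(M)=b_1(M)-1 .
\end{equation}
We need three results from Seiberg-Witten theory, for a closed connected
oriented $4$-manifold $X$.
\begin{enumerate}
\item[(a)] (Taubes~\cite{taubes1,taubes2}) If $X$ has a symplectic form $\omega$
and $b^+>1$, then the canonical $\mathrm{Spin}^c$ structure has Seiberg-Witten
invariant $\pm1$. If in addition $c_1(\omega)\cup[\omega]=0$, then
$c_1(\omega)=0$ in $H^2(X;\Z)$.
\item[(b)] (Bauer~\cite{bauer}, Li~\cite{li}) If $X$ is symplectic with $c_1=0$,
then $b^+\leq3$.
\item[(c)] (Ruberman--Strle~\cite{ruberman-strle} when $H_1(X;\Z)$ is torsion
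free, Baraglia~\cite{baraglia} in general) If $X$ is spin, with $b_1=4$ and
$b^+=b^-=3$, then the invariant of a spin structure is congruent mod $2$ to
$\langle a_1\cup a_2\cup a_3\cup a_4,[X]\rangle$, where $\{a_i\}$ is a basis of
$H^1(X;\Z)$.
\end{enumerate}

The symplectic form below is built like Thurston's form on a surface
bundle~\cite{thurston}, with iteration of $f$ in place of scaling the base.

\begin{proposition}\label{symplectic}
The manifold $M$ has a symplectic form with $c_1=0$, and $b_1(M)$ is $3$ or $4$.
For $k\neq2$, every eigenvalue of $f^*$ on $H^k(M;\R)$ has modulus less than
$\mu$.
\end{proposition}

\begin{proof}
Let $J_n(x)$ be the norm of $\Lambda^2Df^n$ at $x$. Up to a bounded factor it is
the Jacobian of $Df^n$ on $E^u(\xh)$, for any orbit with $x_0=x$. In particular
$J_n\geq C^{-1}\theta^{-2n}$, and the norm of $\Lambda^kDf^n$ is at most
$C\theta^nJ_n$ for $k\neq2$.

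Put $\alpha_n=(f^n)^*\alpha$, and choose positive orthonormal bases $e_1,e_2$ of
$E^u(\xh)$ and $e_3,e_4$ of $E^s$. Then $\alpha_n(e_1,e_2)\geq C^{-1}J_n$, while
$\alpha_n(e_3,e_4)=O(\theta^{2n})$ and the four mixed components are
$O(\theta^{2n}J_n)$. So for large $n$,
\begin{equation}\label{wedge}
\alpha_n\wedge\beta\geq C^{-1}J_n\vol .
\end{equation}
Both $\alpha_n^2=(f^n)^*(\alpha^2)$ and $\beta^2$ are $O(\theta^{2n}J_n)$. It
follows that for large $n$ the form $\omega=\alpha_n+\beta$ is symplectic and is
positive on $E^s$.

Splitting $TM$ into $E^s$ and its $\omega$-orthogonal complement gives
$c_1=e(E^s)+e(TM/E^s)$, and therefore $f^*c_1=c_1$. Two eigenvectors of $f^*$ in
$H^2$ have cup product zero unless their eigenvalues have product $d$. Since
$\lambda<d<\mu$, we conclude that $c_1\cup[\omega]=0$. For the same reason
$[\beta]^2=0$.

The number $\lambda$ is an algebraic integer in $(0,1)$, so no power of it is
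rational. A unimodular lattice of signature $(1,1)$ has just two isotropic
lines, both rational, and so we cannot have $b^+=1$. Hence $b^+\geq2$. Now (a)
gives $c_1=0$, and (b) together with \eqref{betti} gives $b_1\in\{3,4\}$.

Integrating \eqref{wedge} shows that $\int_MJ_n\leq C\mu^n$. So for a form
$\eta$ of degree $k\neq2$, the $L^1$ norm of $(f^n)^*\eta$ is
$O(\theta^n\mu^n)$. This proves the last statement.
\end{proof}

Every finite cover of $M$ is again symplectic with $c_1=0$ and satisfies
\eqref{betti}, so it has $b_1\leq4$. We now replace $M$ by a cover, to which $f$
lifts, whose first Betti number is as large as possible. After this, {\em every
connected finite cover $M'\to M$ induces an isomorphism on rational cohomology}.

Let $L(n)$ be the Lefschetz number of $f^n$. Each fixed point of $f^n$ has index
$+1$, because $u$ is even and the orientations are preserved. So $L(n)$ is the
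number of fixed points, and $L(n)>0$. The same count applies to a lift of $f^n$
to a finite cover, and such a lift has the same Lefschetz number as $f^n$. This
proves the following.

\begin{lemma}\label{count}
Every lift of $f^n$ to a connected finite cover of $M$ has exactly $L(n)$ fixed
points. In particular, if the cover is regular and the lift commutes with the
deck group, then the order of that group divides $L(n)$.
\end{lemma}

We play this divisibility against the small number of terms in $L(n)$, by
Skolem's method of $p$-adic interpolation.

\begin{proposition}\label{ring}
We have $b_1(M)=4$, and the cup product $\Lambda^*H^1(M;\Q)\to H^*(M;\Q)$ is an
isomorphism. No eigenvalue of $f^*$ on $H^1$ has modulus one.
\end{proposition}

\begin{proof}
Suppose that $b_1=3$, so that $b_2=4$. Let $I$ be the image of
$\Lambda^2H^1(M;\Q)$ in $H^2(M;\Q)$. It is invariant under $f^*$, and it is
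isotropic because $\Lambda^4H^1=0$. So its dimension is at most two; we rule out
each value in turn.

If $\dim I=1$, then the eigenvalues of $f^*$ on $I$ and on $H^2/I^\perp$ are
rational. The space $I^\perp/I$ comes from a unimodular lattice of signature
$(1,1)$, and $(f^*)^2$ preserves both of its isotropic lines. Thus all
eigenvalues of $(f^*)^2$ on $H^2$ are rational, whereas $\lambda^2$ is not.

Suppose that $\dim I=2$, and let $z_1,z_2,z_3$ be the eigenvalues on $H^1$. By
duality the eigenvalues on $H^3$ are the $d/z_i$, so
Proposition~\ref{symplectic} gives
\begin{equation}\label{lower}
|z_i|>\lambda\qquad(i=1,2,3).
\end{equation}
The number $|z_1z_2z_3|$ is the index of the image of $f_*$ in
$H_1(M;\Z)/\text{torsion}$, so it is an integer between $1$ and $d$. The kernel
of $\Lambda^2H^1\to I$ is a rational invariant line, say with eigenvalue
$z_1z_2$. Then $z_1z_2$ and $z_3$ are nonzero integers, so at most one $z_i$ has
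modulus less than one. Since $H^2/I$ is dual to $I$, one of $\lambda$ and
$\mu=d/\lambda$ is an eigenvalue on $I$, and so equals $z_iz_j$ for some
$i\neq j$. If $\lambda=z_iz_j$, then \eqref{lower} forces both $|z_i|<1$ and
$|z_j|<1$, which is impossible. If $\mu=z_iz_j$, and $k$ is the remaining index,
then $\lambda=d|z_k|/|z_1z_2z_3|\geq|z_k|$, contrary to \eqref{lower}.

Finally suppose that $I=0$. Let $\pi=\pi_{(1)}\supset\pi_{(2)}\supset\cdots$ be
the rational lower central series. There are exact sequences~\cite{stallings}
$$H_2(\pi;\Q)\to H_2(\pi/\pi_{(j)};\Q)\to(\pi_{(j)}/\pi_{(j+1)})\otimes\Q\to0 .$$
For $j=2$ the first map is dual to the cup product, so it vanishes, and
$\pi/\pi_{(3)}$ is rationally the free nilpotent group of class two on three
generators. The second homology of that group is the cubic part of the free Lie
algebra, of dimension $8$. As $b_2(\pi)\leq b_2(M)=4$, the sequence for $j=3$
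shows that the torsion free nilpotent group $N=\pi/\pi_{(4)}$ has Hirsch length
$h\geq3+3+4=10$.

The map $\phi$ induces a linear automorphism of the rational Lie algebra of $N$.
Fix a large prime $p$, and let $\mathfrak l$ be the $\Z_{(p)}$-span of $\log N$.
By the Mal'cev correspondence (see~\cite[Chapter 6]{segal}), $\mathfrak l$ is a
$\phi$-invariant Lie subring on which $\phi$ is invertible, and
$Q_k=\mathfrak l/p^k\mathfrak l$, with the Campbell--Hausdorff product, is a
quotient group of $N$ of order $p^{hk}$. The eigenvalues of $f^*$ on $H^*(M)$
are units in a finite extension of $\Q_p$. After replacing $f$ by a power, we may
assume that they are all congruent to $1$ mod $p$, and that $\phi$ is the
identity on $Q_1$. Then $\phi^{p^k}$ is the identity on $Q_k$, and
Lemma~\ref{count} gives
\begin{equation}\label{divides}
p^{10k}\ \big|\ L(p^k)\qquad\text{for all }k .
\end{equation}

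To an eigenvalue $z$ associate the $p$-adic number $\log z-\frac12\log d$. By
Poincar\'e duality, the six numbers coming from the even cohomology may be
written $\pm x_1,\pm x_2,\pm x_3$, and the six coming from the odd cohomology
may be written $\pm y_1,\pm y_2,\pm y_3$. Therefore
$$
L(n)\exp\Bigl(-\frac n2\log d\Bigr)
=2\sum_{m\geq1}\frac{n^{2m}}{(2m)!}\sum_{i=1}^3\bigl(x_i^{2m}-y_i^{2m}\bigr),
$$
where the series converges for $n\in\Z_p$ and the exponential factor is a unit.
If the terms with $m=1,2,3$ all vanished, Newton's identities would show that
the $x_i^2$ are a permutation of the $y_i^2$, and $L(n)$ would be zero. So the
series vanishes to order at most six at $n=0$, and the $p$-adic valuation of
$L(p^k)$ is at most $6k+C$. This contradicts \eqref{divides}.

Hence $b_1=4$ and $b^\pm=3$. Since $c_1=0$, the canonical $\mathrm{Spin}^c$
structure comes from a spin structure. By (a) and (c), the $4$-fold cup product
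on $H^1$ is nonzero. The map $\Lambda^*H^1(M;\Q)\to H^*(M;\Q)$ is therefore
injective, and both sides have dimension $16$. Order the eigenvalues on $H^1$ so
that $|z_1|\geq\dots\geq|z_4|$. By Proposition~\ref{symplectic}, the number
$|z_1z_2|\geq\mu$ exceeds both $|z_1|$ and $|z_1z_2z_3|$, so that
$|z_2|>1>|z_3|$.
\end{proof}

\section{End of the proof}
We keep the hypotheses of the last section, and let $A$ be the map induced by
$f$ on $\Gamma=H_1(M;\Z)/\text{torsion}\cong\Z^4$. By Proposition~\ref{ring},
$A$ is hyperbolic, $\det A=d$, and $L(n)=\det(1-A^n)$. Let $K$ be the kernel of
$\pi\to\Gamma$, and put $\Mb=\Mt/K$; we write the action of $\Gamma$ on $\Mb$
additively. Since $d=[K:\phi K]\cdot\det A$, we have $\phi K=K$. So $\ft$
descends to a {\em diffeomorphism} $\fb$ of $\Mb$. We compare it with $A$ by
means of the semiconjugacy of Franks~\cite{franks} and, as in the work of
Manning~\cite{manning}, a count of periodic points.

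\begin{proposition}\label{euclidean}
The space $\Mb$ is homeomorphic to $\R^4$.
\end{proposition}

\begin{proof}
Choose a smooth $\Gamma$-equivariant map $h\colon\Mb\to\Gamma\otimes\R=\R^4$. It
is a proper quasi-isometry, and its degree is nonzero by
Proposition~\ref{ring}. The difference $h\circ\fb-Ah$ descends to a map
$D\colon M\to\R^4$. Write $D=D^u+D^s$ according to the splitting $V^u\oplus V^s$
of $\R^4$ into the expanding and contracting subspaces of $A$, and define a
continuous function on $M_f$ by
$$\Psi(\xh)=\sum_{k\geq0}A^{-k-1}D^u(x_k)-\sum_{k<0}A^{-k-1}D^s(x_k).$$
It satisfies $\Psi(\hat f\xh)=A\Psi(\xh)-D(x_0)$.

Since $K$ is normal and contained in every $\phi^m\pi$, each of the coverings
$f^m\colon M\to M$ becomes trivial over $\Mb$. Thus the pull-back of
$M_f\to M$ to $\Mb$ is a product $\Mb\times\mathcal C$, with $\mathcal C$ a
Cantor set. Denote the covering map $\Mb\times\mathcal C\to M_f$ by
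$(x,c)\mapsto\iota_c(x)$. For each $c$ we get a foliation $W^u_c$ of $\Mb$, pulled
back from $W^u$, and a proper map
$$H_c=h+\Psi\circ\iota_c\colon\Mb\to\R^4$$
with the same degree as $h$. Both depend continuously on $c$. Call a pair
$(q,c)$ {\em periodic} if $\iota_c(q)$ is a periodic orbit. These pairs are dense
in $\Mb\times\mathcal C$, and we claim that
\begin{equation}\label{single}
H_c^{-1}(H_c(q))=\{q\}\qquad\text{for every periodic pair }(q,c).
\end{equation}

Let $n$ be the period, and let $g=\fb^n+v$ be the lift of $f^n$ which fixes $q$.
We first show that $g$ has no other periodic point. Given $j\geq1$, put
$m=L(nj)$. By Lemma~\ref{count}, $g^j$ has $m$ fixed points in $\Mb/m\Gamma$.
The kernel of $1-A^{nj}$ on $\Gamma/m\Gamma$ has order $m$, so the translates of
$q$ by this kernel account for all of them. Hence a fixed point of $g^j$ in $\Mb$
has the form $q+w$ with $A^{nj}w=w$, and then $w=0$.

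The maps $\iota_c\circ g$ and $\hat f^n\circ\iota_c$ cover the same map to $M$
and agree at $q$, so they are equal. It follows that $W^u_c$ is the unstable
foliation of $g$, and that $H_c\circ g=A^nH_c+v$. Because $A$ is hyperbolic and
$H_c$ is proper, the fibre $F$ in \eqref{single} is exactly the set of points
with bounded $g$-orbit. It is thus a compact, locally maximal hyperbolic set. By
the shadowing lemma, the chain recurrent points of $g|_F$ are limits of periodic
points, so $q$ is the only one. Every orbit in $F$ therefore converges to $q$ in
both directions. Such an orbit is itself chain recurrent, and \eqref{single}
follows.

Now fix the $c_0$ for which $\iota_{c_0}\circ\fb=\hat f\circ\iota_{c_0}$; it is
the one given by the constant orbit at our fixed point. Put $H=H_{c_0}$, so that
$H\circ\fb=AH$. We draw two conclusions from \eqref{single}.

First, the fibres of $H$ are connected. Otherwise some fibre $H^{-1}(w)$ is
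covered by disjoint relatively compact open sets $U_1$ and $U_2$, and meets both.
The degree of $H$ is nonzero, so we may assume that $\deg(H,U_1,w)\neq0$. Take
$x\in U_2$ with $H(x)=w$, and a periodic pair $(q,c)$ close to $(x,c_0)$. Then
$q\in U_2$ and $\deg(H_c,U_1,H_c(q))\neq0$. So $H_c(q)$ also has a preimage in
$U_1$, contrary to \eqref{single}.

Second, a stable leaf and an unstable leaf of $\fb$ meet at most once. Suppose
that they meet at distinct points $x$ and $y$. The intersection at $y$ is
transverse, so for a periodic pair $(q,c)$ close to $(x,c_0)$ the leaves $W^s(q)$
and $W^u_c(q)$ meet at a point near $y$. That point has a bounded $g$-orbit,
again contrary to \eqref{single}.

The second conclusion implies that the fibres of $H$ are finite. To see this,
note that $H$ maps stable leaves into cosets of $V^s$ and unstable leaves into
cosets of $V^u$. So if $x$ and $y$ are nearby points of one fibre, then $[x,y]$
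and $[y,x]$ belong to that fibre as well, and together they determine $y$. An
infinite fibre is compact, and so contains infinitely many points of a single
stable or unstable leaf. Suppose the leaf is unstable; in the other case reverse
time.

The fibres of $H$ have uniformly bounded diameter, so there is a $k$ such that
among any $k$ points of a fibre, two are less than $\epsilon$ apart. Take $k$
points of our fibre on the unstable leaf, and iterate $\fb$ until their distances
in the leaf all exceed $r$. They still lie in one fibre, so two of them, say $y$
and $z$, are less than $\epsilon$ apart in $\Mb$. Then $[y,z]$ and $z$ are
distinct points which share both a stable and an unstable leaf. This is
impossible.

Being finite and connected, each fibre of $H$ has at most one point. As $H$ is
proper and has nonzero degree, it is a homeomorphism.
\end{proof}

Theorem~\ref{main} now follows. If $s=0$, then $f$ is expanding, and the result
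is Gromov's~\cite{gromov}. In the remaining cases, Propositions~\ref{codimone}
and~\ref{euclidean} show that a finite cover of $M$ is aspherical, with a
fundamental group which is virtually nilpotent, and is abelian if $s\geq2$. Hence
$M$ is aspherical, and $\pi$ is torsion free and virtually nilpotent. Such a group
is the fundamental group of an infranilmanifold, which is flat if the group is
virtually abelian~\cite{dekimpe}. Finally, closed aspherical $4$-manifolds with
isomorphic virtually polycyclic fundamental groups are
homeomorphic~\cite[\S11.5]{freedman-quinn}.

\section{Some Anosov endomorphisms}
Each case of the proof occurs for an algebraic map. The matrix
$$B=\begin{pmatrix}3&1\\1&1\end{pmatrix}$$
has determinant $2$ and eigenvalues $2\pm\sqrt2$, so $B\oplus B$ defines an
endomorphism of $T^4$ with $s=2$ and $d=4$. Here $\lambda=(2-\sqrt2)^2$ and
$\mu=(2+\sqrt2)^2$, and the form $\omega$ may be taken to have constant
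coefficients. By Rouch\'e's theorem, $t^4-4t^3+2$ has three roots inside the unit
circle, so its companion matrix gives an example with $s=3$ and $d=2$.

The second assertion of Theorem~\ref{main} does not extend to $s=1$. The integral
Heisenberg group is free nilpotent of class two, so $B$ lifts to an endomorphism
of it, which doubles the center. Take the induced map of the Heisenberg
nilmanifold, and multiply by the doubling map of the circle. The result is an
Anosov endomorphism of the Kodaira--Thurston manifold with $s=1$ and $d=8$.

This manifold is symplectic with $c_1=0$, and all of its finite covers have
$b_1=3$. So the case $b_1=3$ in Proposition~\ref{ring} cannot be excluded by the
gauge theory and the self-covering alone. In this example $\dim I=2$, and the
spectral radius of $f^*$ is $2(2+\sqrt2)$ on $H^2$ but $4(2+\sqrt2)$ on $H^3$. The
largest eigenvalue lies in degree $u=3$, whereas for $s=2$
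Proposition~\ref{symplectic} places it in degree two.

\begin{remark}
We have not removed the hypothesis of transitivity. It is used to give the
measures in Proposition~\ref{forms} full support, and again for the density of
periodic pairs in Proposition~\ref{euclidean}. No example of an Anosov
endomorphism of a closed connected manifold which fails to be transitive is known
to us.
\end{remark}

\end{document}
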